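\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,paralist}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Env}{{\mathcal U}}
\renewcommand{\L}{{\mathfrak L}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fg}{{\mathfrak g}}
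\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{\bf\boldmath On the rigidity of rings of integers of type $K(\pi,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_S(p)$ be the pro-$p$ fundamental group of $\Spec(\O_k)\sm S$, where $S$ is a finite set of primes of a number field $k$. For all but finitely many $p$, we show that adding finitely many tame primes to $S$ makes this scheme a $K(\pi,1)$ with a rigid fundamental group. Every automorphism of $G_S(p)$ is then induced by a unique field automorphism, every open subgroup has finite outer automorphism group, and the tame decomposition groups have a group theoretical description. No prime above $p$ has to lie in $S$. In particular, the automorphism statement of the Neukirch--Uchida theorem holds for these finitely presented, tamely ramified pro-$p$ Galois groups.
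\end{abstract}

\section{Introduction}

Let $k$ be a number field, $X=\Spec(\O_k)$, $p$ a prime number and $S$ a finite set of nonarchimedean primes of $k$. We write $S_p$ for the set of primes above $p$, $k_S(p)$ for the largest $p$-extension of $k$ with no ramification outside $S$, and $G_S(p)$ for its Galois group. The scheme $X\sm S$ is called a `$K(\pi,1)$ for $p$' if the natural maps
\[
\phi_i\colon H^i(G_S(p),\F_p)\longrightarrow H^i_{et}(X\sm S,\F_p)
\]
are bijective for all $i$. Building on work of Labute \cite{La}, Schmidt \cite{kpi1,mixed,marked} proved for odd $p$ that this can always be achieved by enlarging $S$.

If one thinks of $X\sm S$ as the complement of a link in a $3$-manifold, then Schmidt's theorem says that the complement can be made aspherical. In topology one can make it hyperbolic \cite{My}. Then every torus subgroup is peripheral, and by Mostow rigidity every automorphism of the fundamental group is geometric. We prove the arithmetic counterparts of these statements.

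\begin{theorem}\label{main}
Let $k$, $p$ and $S$ be as above. Assume that there is no primitive $p$-th root of unity in $k$, nor in $k_\p$ for any $\p\in S\cap S_p$. Let $\Delta\subset\Aut(k)$ be a subgroup which preserves $S$, and let $T$ be a set of primes of Dirichlet density $1$. Then there is a finite $\Delta$-stable subset $T_1\subset T$ such that, with $S'=S\cup T_1$ and $G=G_{S'}(p)$, the following hold.

\smallskip
\begin{compactitem}
\item[\rm (i)] $X\sm S'$ is a $K(\pi,1)$ for $p$.
\item[\rm (ii)] Conjugation induces isomorphisms
\[
\Gal(k_{S'}(p)|k^\Delta)\stackrel{\sim}{\longrightarrow}\Aut(G),\qquad
\Delta=\Aut(X\sm S')\stackrel{\sim}{\longrightarrow}\Out(G).
\]
\item[\rm (iii)] $\Out(H)$ is finite for every open subgroup $H\subset G$.
\end{compactitem}
\end{theorem}

\noindent
{\bf Remarks.} 1. The assumption holds whenever $p$ is odd and unramified in $k$. There is no condition on the class number. The tame case $S\cap S_p=\varnothing$, the mixed case and the case $S\supset S_p$ are all included.

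\smallskip\noindent
2. For $k=\Q$ and $p$ odd, every finite set of prime numbers different from $p$ is thus contained in a finite set $S'\not\ni p$ such that $G_{S'}(p)$ has cohomological dimension $2$ and only inner automorphisms.

\smallskip\noindent
3. The $K(\pi,1)$-property alone implies neither (ii) nor (iii), as $G_{\{p\}}(\Q)(p)\cong\Z_p$ shows. Theorem~\ref{main} concerns a cofinal family of sets $S'$. We do not prove it for all sufficiently large sets, and we do not prove that $G$ determines $k$ among all number fields.

\bigskip
Let $E$ be the set of primes $\p\in S'$ with $N(\p)\equiv1\bmod p$. These are the primes of $S'\sm S_p$ which can ramify in a $p$-extension. The next result is the local correspondence on which Theorem~\ref{main}\,(ii) rests.

\begin{theorem}\label{local}
In Theorem~\ref{main} one can arrange in addition that

\smallskip
\begin{compactitem}
\item[\rm (i)] $T_1\subset E$, and $k_{S'}(p)_\p=k_\p(p)$ for all $\p\in E$,
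\item[\rm (ii)] the decomposition groups of any two different primes of $k_{S'}(p)$ above $E$ have trivial intersection,
\item[\rm (iii)] every closed subgroup of $G$ of the form $\Z_p\rtimes\Z_p$ (the action may be trivial) lies in one of these decomposition groups.
\end{compactitem}
\end{theorem}

\noindent
Hence, in every open subgroup of $G$, the decomposition groups of the primes above $E$ are exactly the maximal closed subgroups of the form $\Z_p\rtimes\Z_p$.

\bigskip
For absolute Galois groups, the analogues of Theorem~\ref{local} and of Theorem~\ref{main}\,(ii) are due to Neukirch and to Ikeda, Iwasawa and Uchida, see \cite{NSW}, Chapter XII. Ivanov \cite{Iv} studied the local correspondence for the full group $G_S$ when prime numbers are invertible on $X\sm S$. Shimizu \cite{Sh} proved a Neukirch--Uchida theorem for large infinite sets $S$. For maximal pro-$p$ quotients of absolute Galois groups see \cite{Sh2} and \cite{cplx}. These approaches use a Hasse principle for $H^2$. In the tame case of Theorem~\ref{main} this principle fails for small open subgroups of $G$, and no open subgroup has a quotient $\Z_p$. We know of no earlier computation of $\Out(G_S(p))$ for an infinite tame group with $S$ finite.

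Our proof uses the theory of mild groups of Anick and Labute \cite{An,La} instead. The idea of prescribing linking numbers by Chebotarev's theorem so that the relations become bipartite is due to Labute and Schmidt. Weighted filtrations were used for this purpose by Forr\'e \cite{Fo} and by Feuerpfeil, Hamza and Lim \cite{FHL}. What is new is the computation of the abelian subalgebras and derivations of the resulting graded Lie algebra. To exclude accidental symmetries we choose the linking numbers at random, as Erd\H os and R\'enyi \cite{ER} did for graphs.

\section{A class of quadratic algebras}

From now on $p$ is odd, and vector spaces are over $\F_p$. Let $\fg$ be a Lie algebra with enveloping algebra $\Env(\fg)$, and let $\L\subset\Env(\fg)$ be the restricted Lie algebra of primitive elements. We use the following consequences of the Poincar\'e--Birkhoff--Witt theorem (PBW). The ring $\Env(\fg)$ is a domain, and it is the restricted enveloping algebra of $\L$. The elements $x^{p^i}$, with $i\ge0$ and $x$ in a basis of $\fg$, form a basis of $\L$. Moreover,
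\begin{equation}\label{pbw}
[\L,\L]\subset[\fg,\fg],\qquad\text{and}\qquad x^p\notin\fg\ \text{ for } 0\neq x\in\L .
\end{equation}

For a finite dimensional vector space $U$, let $\T(U)$ be the tensor algebra and $\L(U)\subset\T(U)$ the free restricted Lie algebra. Restricted subalgebras of free restricted Lie algebras are free, by Witt's theorem \cite{Wi,BKS}. So the abelian ones are generated by one element.

\begin{lemma}\label{free} Put $\T=\T(U)$, let $0\neq u\in U$ and $f=u^{p^i}$.

\smallskip
\begin{compactitem}
\item[\rm (i)] Let $u_1,\dots,u_d$ be a basis of $U$ and $I\subset\{1,\dots,d\}$. Let $M$ be the span of the monomials which contain some $u_j$ with $j\notin I$. If $\sum_{j\in I}[u_j,m_j]=0$ with $m_j\in M$, then all $m_j$ vanish.
\item[\rm (ii)] The centralizer of $f$ in $\T$ is $\F_p[u]$.
\item[\rm (iii)] Let $a\in\L(U)$ be homogeneous. If $a\in\T u$, then $a\in\F_p[u]$. If $a\in f\T+\T u$, then $a\in[f,\L(U)]+\F_p[u]$.
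\end{compactitem}
\end{lemma}

\begin{proof}
(i) Among the monomials occurring in the $m_j$, choose one, say $\mu$ in $m_l$, whose initial segment of letters with index in $I$ is longest. Then $u_l\mu$ cannot cancel in the sum.

(ii) Take $u_1=u$ and $I=\{1\}$. Then $\T=\F_p[u]\oplus M$, and $\ad f=(\ad u)^{p^i}$ is injective on $M$. Note that $M$, being graded, is a free $\F_p[\ad u]$-module. Hence so is $M\otimes M$ with the diagonal action.

(iii) Let $\T'$ be the enveloping algebra of the Lie ideal generated by $u_2,\dots,u_d$. Its augmentation ideal lies in $M$. By PBW we have
\[
\T=\T'\oplus\T u,\qquad f\T+\T u=[f,\T']\oplus\T u,
\]
and $a=a'+cu^n$ with $a'\in\T'$ primitive. This gives the first assertion. In the second case $a'=[f,z]$ with $z$ in the augmentation ideal of $\T'$. The reduced coproduct of $z$ lies in $M\otimes M$ and is killed by $\ad f$. So it vanishes, i.e.\ $z\in\L(U)$.
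\end{proof}

We call a family of nonzero vectors in $U$ \emph{rich} if it contains a basis $u_1,\dots,u_d$, $d\geq 3$, with the following property. For any three different indices $i,j,l$, some member of the family has coordinate $0$ at $i$ and nonzero coordinates at $j$ and $l$.

\begin{lemma}\label{rich}
Let $\delta$ be a homogeneous derivation of $\T(U)$ of degree $n\geq1$ with $\delta(U)\subset\L(U)$. Assume that $\delta(u)\in[u,\L(U)]+\F_p[u]$ for all $u$ in a rich family. Then $\delta=\ad z$ for some $z\in\L(U)$.
\end{lemma}

\begin{proof}
For $u$ in the family write $\delta(u)=[u,z_u]+c_uu^{n+1}$ with $z_u\in\L(U)$ of degree $n$. For $u=u_j$ we write $z_j,c_j$. If $u=\sum_{j\in I}t_ju_j$ with all $t_j\neq0$, then $\sum_{j\in I} t_j[u_j,z_j-z_u]$ involves only letters with index in $I$. By Lemma~\ref{free}\,(i), so does $z_j-z_u$ for each $j\in I$.

By richness, a monomial containing $u_i$ therefore has the same coefficient in all $z_j$ with $j\neq i$. As $d\geq3$, a monomial containing two different letters has the same coefficient in all $z_j$. So there is an element $z$ with $z-z_j\in\F_pu_j^n$ for all $j$. Setting all letters but $u_1$ equal to zero in $z_2-z_1$, we see that $z-z_1$ is primitive. Hence so is $z$.

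After adding $\ad z$ to $\delta$, we have $\delta(u_j)=c_ju_j^{n+1}$ for all $j$. If $n=1$, then $c_j=0$, since $u_j^2$ is not primitive. Let $n\geq2$, fix $j$, and choose a member $u=\sum t_lu_l$ with $t_j\neq0$ and $u\notin\F_pu_j$. The element $\delta(u)=\sum t_lc_lu_l^{n+1}$ maps to zero in $(U/\F_pu)\otimes U^{\otimes(n-1)}\otimes(U/\F_pu)$. The middle factors $u_l^{n-1}$ are linearly independent, so $c_j=0$.
\end{proof}

Now let $U,W$ be finite dimensional vector spaces, and let $(u_e,w_e)_{e\in E}$ be a finite family in $U\times W$ which satisfies the following conditions.

\medskip
\begin{compactitem}
\item[(C1)] The tensors $u_e\otimes w_e$ are linearly independent, and every tensor of rank one in their span $R$ is a multiple of one of them.
\item[(C2)] The families $(u_e)$ in $U$ and $(w_e)$ in $W$ are rich.
\end{compactitem}

\medskip\noindent
By (C1), the only nonzero subspaces of $R$ of the form $U'\otimes W'$ are the lines $\F_p\,u_e\otimes w_e$. In particular, the $u_e$ are pairwise linearly independent, and so are the $w_e$.

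Let $\fg$ be the Lie algebra generated by $U\oplus W$ with relations $[u_e,w_e]=0$. Put $A=\Env(\fg)$, and let $\L$ be the set of its primitive elements. We give $U$ the \emph{weight} $2$ and $W$ the weight $3$. `Homogeneous' will refer to this grading, and $A_+$ is the augmentation ideal. After Gaussian elimination, the relations have pairwise different leading monomials, each a letter from $U$ followed by a letter from $W$. Such monomials do not overlap. By Anick's criterion (\cite{An}, see also \cite{Fo}, Theorem 2.6), the relations are strongly free, i.e.\ the Hilbert series of $A$ is given by
\begin{equation}\label{hilb}
A(t)^{-1}=1-(\dim U)\,t^2-(\dim W)\,t^3+(\# E)\,t^5 .
\end{equation}

Put $B=\T(U)\otimes\T(W)$, $J=\ker(A\to B)$ and $\fn=\fg\cap J$. We view $\T(U)$ and $\T(W)$ as subalgebras of $A$. Every $x\in\L$ has a unique decomposition
\[
x=x_U+x_W+x_J,\qquad x_U\in\L(U),\ x_W\in\L(W),\ x_J\in\L\cap J.
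\]
Finally, put $C=(U\otimes W)/R$, and let $N=B\otimes C$ be the free left $B$-module on $C$.

\begin{lemma}\label{struct}
The Lie algebra $\fn$ is free and $\fn/[\fn,\fn]\cong N$. For $m\geq1$, the adjoint action makes $J^m/J^{m+1}$ a free $B$-module, isomorphic to $N^{\otimes m}\otimes B$.
\end{lemma}

\begin{proof}
The ideal $\fn$ is generated by the $[u,w]$, $u\in U$, $w\in W$. Hence $N$ surjects onto $\fn/[\fn,\fn]$. A graded linear lift $N\to\fn$ gives a surjection $\T(N)\to\Env(\fn)$. By PBW and (\ref{hilb}), the inverse of the Hilbert series of $\Env(\fn)$ is
\[
B(t)/A(t)=1-(\dim C)\,t^5B(t)=1-N(t).
\]
So the surjection is bijective. Again by PBW, $J^m/J^{m+1}\cong N^{\otimes m}\otimes B$ with the diagonal action. Over a Hopf algebra, the tensor product of a free module with any module is free.
\end{proof}

In each weight the $J$-adic filtration is finite. Since $B$ is a domain, and free over $\T(U)$ and over $\F_p[u_e,w_e]$, Lemma~\ref{struct} has the following consequences.

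\medskip
\begin{compactitem}
\item[(J1)] If $x\in\L\sm J$, then $\ad x$ is injective on $J$. The same holds for the diagonal action on $J\otimes A+A\otimes J$.
\item[(J2)] If $u_1,\dots,u_d\in U$ are linearly independent and $\sum[u_j,z_j]=0$ with $z_j\in J$, then all $z_j$ vanish.
\item[(J3)] Let $f=u_e^{p^i}$ and $g=w_e^{p^j}$. If $x,y\in J$ satisfy $[f,y]=[g,x]$, then $x=[f,z]$ and $y=[g,z]$ for some $z\in J$. The same holds in $J^m/J^{m+1}$.
\end{compactitem}

\medskip\noindent
Let $\partial\colon J\to J/JA_+=N$ be the projection. We have $\partial[x,y]=x\,\partial y$ for $x\in A_+$ and $y\in J$. Let $a=\sum a_iu_i\in\T(U)$ and $b=\sum b_jw_j\in\T(W)$, with $u_i\in U$ and $w_j\in W$. The Leibniz rule gives
\begin{equation}\label{del}
\partial[a,b]=\sum_{i,j}a_i\otimes b_j\otimes(u_i\otimes w_j\bmod R).
\end{equation}
We denote by $\fd_e\subset\L$ the abelian restricted subalgebra spanned by all $u_e^{p^i}$ and $w_e^{p^j}$. The former have even and the latter odd weight. So a homogeneous element of $\fd_e$ is a multiple of a single such power. We have $\fd_e\cap[\L,\L]=0$ by (\ref{pbw}), and $\fd_e\cap\fd_{e'}=0$ for $e\neq e'$.

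\begin{lemma}\label{commute}
Let $a\in\L(U)$ and $b\in\L(W)$ be nonzero and homogeneous. If $\partial[a,b]\in aN+bN$, then $a,b\in\fd_e$ for some $e$.
\end{lemma}

\begin{proof}
In (\ref{del}), the $a_i$ have smaller degree than $a$, and the $b_j$ have smaller degree than $b$. Hence $\partial[a,b]=0$. Let $U'$ and $W'$ be the smallest subspaces with $a\in\T(U)U'$ and $b\in\T(W)W'$. Then $U'\otimes W'\subset R$, so $U'=\F_pu_e$ and $W'=\F_pw_e$ for some $e$. Now apply Lemma~\ref{free}\,(iii).
\end{proof}

\begin{proposition}\label{torus} Let $e\in E$, $f=u_e^{p^i}$ and $g=w_e^{p^j}$.

\smallskip
\begin{compactitem}
\item[\rm (i)] The centralizers of $f$ and of $g$ in $\L$ are both equal to $\fd_e$.
\item[\rm (ii)] Let $\nu\geq1$, and let $x,y\in\L$ be homogeneous of weights $\wt f+\nu$ and $\wt g+\nu$, with $[f,y]=[g,x]$. Then there is a $z\in\L$ of weight $\nu$ with $x\equiv[f,z]$ and $y\equiv[g,z]\bmod\fd_e$.
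\end{compactitem}

\smallskip\noindent
Furthermore, a graded abelian restricted subalgebra $\fh\subset\L$ is either generated by one homogeneous element or contained in some $\fd_e$.
\end{proposition}

\begin{proof}
(i) By symmetry it suffices to treat $f$. Let $x\in\L$ be homogeneous with $[f,x]=0$. Reducing modulo $J$, we get $x_U\in\fd_e$ from Lemma~\ref{free}\,(ii). So we may assume $x_U=0$. Then $\partial[f,x_W]=-f\,\partial x_J$, and Lemma~\ref{commute} gives $x_W\in\fd_e$. Finally, $x_J=0$ by (J1).

(ii) Reducing modulo $J$, we get $[f,y_U]=0=[g,x_W]$. So $y_U$ and $x_W$ lie in $\fd_e$, and we may assume that they vanish. Applying $\partial$, we obtain
\[
\partial[f,y_W]+\partial[x_U,g]\in fN+gN .
\]
Grade $N$ by the weight of the factor $\T(U)$. As $\nu>0$, the two summands have different weights, so each lies in $fN+gN$. The kernel of $U\to C$, $u\mapsto u\otimes w_e$, is $\F_pu_e$. Reading (\ref{del}) in $\T(U)/f\T(U)\otimes\T(W)/g\T(W)\otimes C$, we conclude that
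\[
x_U\in f\T(U)+\T(U)u_e .
\]
By Lemma~\ref{free}\,(iii), $x_U\equiv[f,z_1]\bmod\fd_e$ with $z_1\in\L(U)$. In the same way $y_W\equiv[g,z_2]$ with $z_2\in\L(W)$. Subtracting $[f,z_1+z_2]$, $[g,z_1+z_2]$ and elements of $\fd_e$, we reduce to the case $x,y\in J$. Now (J3) yields $z\in J$. The reduced coproduct of $z$ is killed by $\ad f$, so $z\in\L$ by (J1).

It remains to prove the last assertion. The $p$-th power map makes $\fh$ a torsion-free module over a polynomial ring $\F_p[\pi]$. As $\fh$ is positively graded, this module is free on homogeneous generators. Assume that its rank is at least $2$. The restricted Lie algebra $\L\cap J$ consists of the primitive elements of $\Env(\fn)$, so it is free. Hence $\fh\not\subset J$ by Witt's theorem, and then $\fh\cap J=0$ by (J1).

The projections of $\fh$ to $\L(U)$ and to $\L(W)$ have rank at most $1$, so both have a nonzero kernel. Therefore we find homogeneous $x,y\in\fh$ with $x_U\neq0=x_W$ and $y_U=0\neq y_W$. The equation $\partial[x,y]=0$ and Lemma~\ref{commute} show, after rescaling, that $x_U=f$ and $y_W=g$ for suitable $e,i,j$. Thus
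\[
[f,y_J]-[g,x_J]+[x_J,y_J]=0.
\]
Suppose that $x_J$ and $y_J$ do not both vanish, and let $m$ be maximal with $x_J,y_J\in J^m$. By (J3), their classes in $J^m/J^{m+1}$ are $[f,z]$ and $[g,z]$ with $z$ of weight $0$. But then $z=0$, a contradiction. So $f\in\fh$, and (i) gives $\fh\subset\fd_e$.
\end{proof}

Let $\delta$ be a derivation of $A$ with $\delta(U\oplus W)\subset\L$. We call the maps $u\mapsto\delta(u)_W$ on $U$ and $w\mapsto\delta(w)_U$ on $W$ its \emph{cross terms}. Applying $\delta$ to $[u_e,w_e]=0$ and reducing modulo $J$, we find
\begin{equation}\label{cross}
\delta(u_e)_W\in\F_p[w_e],\qquad\delta(w_e)_U\in\F_p[u_e].
\end{equation}

\begin{proposition}\label{der}
Let $\delta$ be as above and homogeneous of weight $\nu\geq1$. If its cross terms vanish, then $\delta=\ad z$ with $z\in\L$. The cross terms always vanish if $\nu\geq3\,\#E$. In particular, $\Ext^1_A(\F_p,\L)=H^1(\fg,\L)$ is finite dimensional.
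\end{proposition}

\begin{proof}
By Proposition~\ref{torus}\,(ii), there are $z_e\in\L$ with
\begin{equation}\label{locinner}
\delta(u_e)\equiv[u_e,z_e],\qquad\delta(w_e)\equiv[w_e,z_e]\mod\fd_e .
\end{equation}
So Lemma~\ref{rich} applies to the derivations of $\T(U)$ and $\T(W)$ given by $u\mapsto\delta(u)_U$ and $w\mapsto\delta(w)_W$. If the cross terms vanish, we may therefore assume $\delta(U\oplus W)\subset J$.

Reducing (\ref{locinner}) modulo $J$, and using (\ref{pbw}) in $B$, we now see that both congruences are equalities. We also see that $(z_e)_U$ and $(z_e)_W$ lie in $\fd_e$. So we may take $z_e\in J$. Let $u_1,\dots,u_d$ be the basis contained in the rich family $(u_e)$, and write $u_e=\sum t_ju_j$. Then $\sum t_j[u_j,z_j-z_e]=0$, so $z_j=z_e$ whenever $t_j\neq0$, by (J2). By richness, all $z_e$ are equal. As the $u_e$ and $w_e$ generate $A$, the derivation $\delta$ is inner.

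Now let $\nu\geq3\,\#E$. By (\ref{cross}), $\delta(u_e)_W=c_ew_e^n$ with $n\geq\#E$ independent of $e$. The powers $w_e^n$ are linearly independent, because the $w_e$ are pairwise so. Each $u_j$ occurs in a linear relation among the $u_e$, hence $c_j=0$. The other cross term is treated in the same way.
\end{proof}

\section{Rigid pro-$p$-groups}

We keep the notation of the last section. Let $F$ be a free pro-$p$-group on generators $x_i$ which correspond to a basis of $U$ and a basis of $W$. We filter $\F_p[[F]]$ by giving $x_i-1$ the weight $2$ or $3$, respectively. For a group element $h\neq1$, we denote by $\wt h$ and $\ini h$ the weight and the initial form of $h-1$. In this section we consider a group $G=F/(r_e)_{e\in E}$ with
\begin{equation}\label{pres}
r_e=\sigma_e\tau_e\sigma_e^{-1}\tau_e^{-n_e},\qquad 1\neq n_e\in1+p\Z_p,\qquad\{\ini\sigma_e,\ini\tau_e\}=\{u_e,w_e\}.
\end{equation}
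As $\tau_e^{n_e-1}$ has weight at least $6$, we have $\ini r_e=\pm[u_e,w_e]$. These forms are strongly free, i.e.\ the presentation is mild.

We endow $\Lambda=\F_p[[G]]$ with the quotient filtration $(\Lambda_n)$ and put $G_n=G\cap(1+\Lambda_n)$. The main theorem on mild groups (\cite{La}, \cite{Fo}; see \cite{FHL}, \S1.2 for this formulation) says that
\[
\gr\Lambda=A,\qquad\gr G=\L,\qquad\cd G=2 .
\]
Since $A$ is a domain, $\ini(h^p)=(\ini h)^p$ for $1\neq h\in G$. We will repeatedly use the following observation. If $K\subset G$ is a closed subgroup and $h\notin K$, then the coset $hK$ contains an element of maximal weight, and the initial form of this element is not in $\gr K$. The same holds for $Kh$.

Let $D_e\subset G$ be the closed subgroup generated by $\sigma_e$ and $\tau_e$. Its elements have the form $\tau_e^i\sigma_e^j$. The weights of nontrivial powers of $\tau_e$ and of $\sigma_e$ differ in parity. Hence $D_e=\langle\tau_e\rangle\rtimes\langle\sigma_e\rangle\cong\Z_p\rtimes\Z_p$ and $\gr D_e=\fd_e$.

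\begin{proposition}\label{tori}
{\rm (i)} If $D_e\cap hD_{e'}h^{-1}\neq1$, then $e=e'$ and $h\in D_e$.

\smallskip\noindent
{\rm (ii)} Every closed subgroup $H\cong\Z_p\rtimes\Z_p$ of $G$ is conjugate to a subgroup of some $D_e$.
\end{proposition}

\begin{proof}
(i) Conjugation preserves initial forms, so $e=e'$. Suppose $h\notin D_e$. We may assume $\ini h\notin\fd_e$. Take $1\neq s\in D_e$ with $h^{-1}sh\in D_e$. The commutator of $s$ and $h$ lies in $D_e$. Hence $[\ini s,\ini h]\in\fd_e\cap[\L,\L]=0$, which contradicts Proposition~\ref{torus}\,(i).

(ii) Write $H=\langle s\rangle\rtimes\langle t\rangle$. All commutators in $H$ lie in $\langle s^p\rangle$, so $\gr H$ is abelian by (\ref{pbw}). It is not generated by one homogeneous element, as $H$ is not procyclic. By Proposition~\ref{torus}, $\gr H\subset\fd_e$ for some $e$.

Replace $t$ first by a nontrivial power of weight at least $\wt s$, and then by an element of maximal weight in its coset modulo $\langle s\rangle$. After passing to powers with exponents in $\Z_p^\times$, the initial forms $f=\ini s$ and $g=\ini t$ are $u_e^{p^i}$ and $w_e^{p^j}$ in some order. Let $\beta$ and $\gamma$ be the weights of $f$ and $g$. We have $tst^{-1}=s^n$ with $n\in1+p\Z_p$, that is,
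\[
ts-st=(s^{n-1}-1)st .
\]
Since $f$ and $g$ commute, $s^{n-1}\in G_{\beta+\gamma+1}$.

Assume that $s\in s_0G_{\beta+\nu}$ and $t\in t_0G_{\gamma+\nu}$ with $s_0,t_0\in D_e$. This holds for $\nu=1$. Let $x,y\in\L$ be the classes of $s_0^{-1}s$ and $t_0^{-1}t$ in weights $\beta+\nu$ and $\gamma+\nu$. If $n-1=p^mn'$ with a unit $n'$, then $s^{n-1}-1=(s^{n'}-1)^{p^m}$ and $p^m\beta>\beta+\gamma$. So replacing $s,t$ by $s_0,t_0$ does not change the right hand side of the displayed equation modulo $\Lambda_{\beta+\gamma+\nu+1}$. For $n=1$ this is obvious.

It follows that $s_0^nt_0-t_0s_0$ lies in $\Lambda_{\beta+\gamma+\nu}$ and has the class $[g,x]-[f,y]$. Being the class of a difference of two elements of $D_e$, this lies in $\fd_e\cap[\L,\L]=0$. Let $z$ be the element given by Proposition~\ref{torus}\,(ii). After conjugating $s$ and $t$ by an element of $G_\nu$ with class $z$, our assumption holds for $\nu+1$. The product of the conjugating elements converges.

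Thus we may assume $s\in D_e$. Since $H$ normalizes $\langle s\rangle$, part (i) gives $H\subset D_e$.
\end{proof}

By Proposition~\ref{tori}, the conjugates of the $D_e$ are the maximal closed subgroups of the form $\Z_p\rtimes\Z_p$. So every $\alpha\in\Aut(G)$ induces a permutation $\pi$ of $E$ such that $\alpha(D_e)$ is conjugate to $D_{\pi e}$. The resulting isomorphism $D_e\to D_{\pi e}$ maps $\langle\tau_e\rangle$ onto $\langle\tau_{\pi e}\rangle$, because $\langle\tau_e\rangle$ is the preimage of the torsion subgroup of $D_e^{ab}$.

Put $\xi_e=\ini\tau_e$, and let $W_0$ be the span of those $\xi_e$ which lie in $W$. We need one more condition.

\medskip
\begin{compactitem}
\item[(C3)] $U$ is spanned by the $\xi_e$ which it contains, and for every $e$ there is an $e'\neq e$ with $w_e\equiv w_{e'}\bmod W_0$.
\end{compactitem}

\begin{proposition}\label{inner}
Assume {\rm (C3)}. Then every automorphism $\alpha$ of $G$ which is trivial on $G/G^p[G,G]$ is inner.
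\end{proposition}

\begin{proof}
Assume that $\alpha(x_i)-x_i\in\Lambda_{\wt x_i+\nu}$ for all $i$. This holds for $\nu=1$, since $G^p[G,G]\subset G_4$. Then $(\alpha-1)\Lambda_n\subset\Lambda_{n+\nu}$ for all $n$, and $\alpha-1$ induces a derivation $\delta$ of $A$ of weight $\nu$. It maps $\ini h$ to the class of $h^{-1}\alpha(h)$, so $\delta(\L)\subset\L$. We show that its cross terms vanish.

The permutation $\pi$ is trivial, so $\alpha(\tau_e)=h^{-1}\tau_e^ch$ with $c\in1+p\Z_p$. Changing $h$ within $D_eh$, and $c$ accordingly, we may assume that $h=1$ or $\ini h\notin\fd_e$. We have
\[
\tau_e^{-1}\alpha(\tau_e)=\tau_e^{c-1}\cdot(\tau_e^{-c}h^{-1}\tau_e^ch).
\]
If the first factor is nontrivial, its initial form lies in $\fd_e\cap\F_p[\xi_e]$. If $h\neq1$, then the second factor has the initial form $[\xi_e,\ini h]$, which is nonzero by Proposition~\ref{torus}\,(i). These two forms cannot cancel. Hence
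\[
\delta(\xi_e)\in\F_p[\xi_e]+[\xi_e,\L].
\]
Therefore the cross terms vanish on $U$ and on $W_0$. With $e,e'$ as in (C3), the element $\delta(w_e)_U=\delta(w_{e'})_U$ has positive weight and lies in $\F_p[u_e]\cap\F_p[u_{e'}]$ by (\ref{cross}). So it is zero.

By Proposition~\ref{der}, $\delta$ is inner. After composing $\alpha$ with the conjugation by a suitable element of $G_\nu$, our assumption holds for $\nu+1$. Passing to the limit, we see that $\alpha$ is inner.
\end{proof}

\begin{proposition}\label{finite}
For every open subgroup $H\subset G$, the group $\Out(H)$ is finite.
\end{proposition}

\begin{proof}
Put $H_n=H\cap G_n$. The restricted subalgebra $\fh=\gr H$ has finite codimension in $\L$. Let $A'\subset A$ be its restricted enveloping algebra. Then $A$ is free of finite rank over $A'$. The $A$-module $M=A\otimes_{A'}\F_p$ is finite dimensional and graded, so its composition factors are trivial. By Shapiro's lemma and Proposition~\ref{der}, the spaces
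\[
\Tor_1^{A'}(\F_p,\F_p)=\Tor_1^A(\F_p,M),\qquad\Ext^1_{A'}(\F_p,\L)=\Ext^1_A(M,\L)
\]
are finite dimensional. The first fact shows that $\fh$ is finitely generated. The second space consists of the restricted derivations $\fh\to\L$ modulo the inner ones \cite{Ho}. So there is a $\nu_0\geq1$ such that every restricted derivation of $\fh$ of weight $\nu\geq\nu_0$ is of the form $\ad z$ with $z\in\L_\nu=\fh_\nu$.

Choose $h_1,\dots,h_r\in H$ whose initial forms generate $\fh$. Let $\Lambda'_n\subset\Lambda_n$ be the closed span of the products of the $h_i-1$ of total weight at least $n$. The closed subgroups $H\cap(1+\Lambda_n')$ of $H_n$ surject onto $\fh_n$ for all $n$. Hence they are equal to $H_n$.

Let $\alpha\in\Aut(H)$ satisfy $h_i^{-1}\alpha(h_i)\in H_{\wt h_i+\nu}$ for all $i$, where $\nu\geq\nu_0$. Then $(\alpha-1)\Lambda'_n\subset\Lambda'_{n+\nu}$, so $h^{-1}\alpha(h)\in H_{n+\nu}$ for all $h\in H_n$. Expanding commutators and $p$-th powers in $\Lambda$, one sees that $h\mapsto h^{-1}\alpha(h)$ induces a restricted derivation of $\fh$ of weight $\nu$. This derivation is inner, and the limit argument of Proposition~\ref{inner} shows that $\alpha$ is inner. So the inner automorphisms form an open subgroup of the profinite group $\Aut(H)$.
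\end{proof}

\section{Choice of the auxiliary primes}

We return to the situation of Theorem~\ref{main}. As $\zeta_p\notin k$,\ the prime $p$ is odd. We remove from $T$ the primes in $S\cup S_p$ and those which are ramified or of degree greater than $1$ over $\Q$. Then we replace $T$ by $\bigcap_{\gamma\in\Delta}\gamma T$. Now $T$ is $\Delta$-stable and still has density $1$, and its elements have trivial stabilizer in $\Aut(k)$.

For a finite set of primes $\Sigma$, let $V(\Sigma)$ be the maximal elementary abelian quotient of $G_\Sigma(p)$. Consider the finite group
\[
K(\Sigma)=\{a\in k^\times/k^{\times p}\mid v_\p(a)\equiv0\bmod p\text{ for all }\p\notin\Sigma\}.
\]
Denoting the id\`ele class group by $C_k$, we have the exact sequence of compact groups
\begin{equation}\label{cft}
K(\Sigma)\longrightarrow\prod_{\p\in\Sigma}k_\p^\times/p\times\prod_{\p\notin\Sigma}\O_\p^\times/p\longrightarrow C_k/p .
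\end{equation}
We call $v_p(N(\q)-1)$ the \emph{level} of a prime $\q$. The following lemma is a variant of \cite{marked}, Lemma 5.2.

\begin{lemma}\label{cheb}
Let $\Sigma$ be finite, let $v\in V(\Sigma)$, and let $c_\p\in\F_p$ be given for $\p\in\Sigma$. Then there are a prime $\q\in T\sm\Sigma$ of positive level and a character $\chi\in H^1(k,\F_p)$ such that

\smallskip
\begin{compactitem}
\item[\rm (i)] the Frobenius of $\q$ in $V(\Sigma)$ is $v$,
\item[\rm (ii)] $\chi$ is ramified exactly at $\q$, and $\chi(\mathrm{Frob}_\p)=c_\p$ for all $\p\in\Sigma$.
\end{compactitem}

\smallskip\noindent
If $v=0$, then the level of $\q$ can be made arbitrarily large.
\end{lemma}

\begin{proof}
Put $k'=k(\mu_p)$ and $L=k'(\sqrt[p]{K(\Sigma)})$, and fix an isomorphism $\mu_p\cong\F_p$. As $[k':k]$ is prime to $p$, Kummer theory identifies $\Gal(L|k')$ with the dual of $K(\Sigma)$. The group $\Gal(k'|k)$ acts on it by the cyclotomic character, which is nontrivial. Hence $L$ is linearly disjoint over $k'$ from every abelian extension of $k$ containing $k'$.

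Apply Chebotarev's theorem over $k'$. We find a prime $\q\in T\sm\Sigma$ which splits in $k'$ and satisfies (i), and such that the $p$-th power residue symbol $\varphi\colon\O_\q^\times\to\F_p$ of a suitable prime above $\q$ satisfies
\[
\varphi(a)=-\sum_{\p\in\Sigma}c_\p v_\p(a)\qquad\text{for all }a\in K(\Sigma).
\]
If $v=0$, we may also require $\q$ to split in any given field $k(\mu_{p^n})$. The character $\varphi+\sum c_\p v_\p$ of the middle term of (\ref{cft}) vanishes on $K(\Sigma)$. So it extends to $C_k/p$, and class field theory yields $\chi$.
\end{proof}

Every nontrivial element of $K(\varnothing)$ fails to be a local $p$-th power at a positive proportion of the primes of positive level. By adding finitely many such primes from $T$ to $S$, we obtain a $\Delta$-stable set $S_1$ with the following property. Let $E_1$ be the set of primes of positive level in $S_1$. Then
\begin{equation}\label{three}
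\text{every }1\neq a\in K(\varnothing)\text{ satisfies }a\notin k_\p^{\times p}\text{ for at least three }\p\in E_1 .
\end{equation}
Put $V_1=V(S_1)$.

We will add to $S_1$ a finite $\Delta$-stable set $Q\subset T\sm S_1$ of primes of positive level. It comes with characters $\chi_\fb\in H^1(k,\F_p)$, $\fb\in Q$, such that $\chi_\fb$ is ramified exactly at $\fb$ and $\gamma\chi_\fb=\chi_{\gamma\fb}$ for $\gamma\in\Delta$. Given such data, we denote by $\theta(\fb)\in V_1$ the Frobenius of $\fb\in Q$, and we define the linking numbers
\[
\lambda(\fa,\fb)=\chi_\fb(\mathrm{Frob}_\fa),\qquad\fa\in E_1\cup Q,\ \fb\in Q,\ \fa\neq\fb .
\]
They satisfy $\lambda(\gamma\fa,\gamma\fb)=\lambda(\fa,\fb)$. We have no control over the linking numbers of primes in the same $\Delta$-orbit, and none will be needed.

\begin{proposition}\label{choice}
There are such data, with a partition $Q=Q_1\sqcup Q_2$ into $\Delta$-stable sets and a system of representatives $Y$ for the orbits in $Q_1$, such that the following hold. In {\rm (c)} and {\rm (d)}, $Z\subset Q$ is any union of at most three orbits, and $f,f'\colon Z\to\F_p$ are any functions.

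\smallskip
\begin{compactitem}
\item[\rm (a)] $\lambda(\fb,\fb')=0$ for different $\fb,\fb'\in Y$.
\item[\rm (b)] For $\fc\in Q_2$ we have $\theta(\fc)=0$, and the only primes in $E_1\cup Q$ of the same level as $\fc$ are those in $\Delta\fc$.
\item[\rm (c)] There is a $\fc\in Q_2\sm Z$ with $\lambda(\fc,-)=f$ and $\lambda(-,\fc)=f'$ on $Z$.
\item[\rm (d)] Assume that $f$ and $f'$ vanish on $Z\cap Y$. Let $f''\colon E_1\to\F_p$ and $v\in V_1$ be given. Then there is a $\fb\in Y\sm Z$ with $\lambda(\fb,-)=f$ and $\lambda(-,\fb)=f'$ on $Z$, with $\lambda(-,\fb)=f''$ on $E_1$, and with $\theta(\fb)=v$.
\end{compactitem}
\end{proposition}

\begin{proof}
First let $Q_1$ and $Q_2$ be abstract $\Delta$-sets, each consisting of $m$ free orbits, and choose representatives $Y$ and $Y_2$. The group $\Delta$ acts freely on the pairs $(\fa,\fb)\in(E_1\cup Q)\times Q$ with $\fa\notin\Delta\fb$. Put $\lambda=0$ on the orbits of pairs which meet $Y\times Y$, and put $\theta=0$ on $Q_2$. Choose the values of $\lambda$ on the other orbits of pairs, and the values of $\theta$ on $Y$, independently and uniformly at random.

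Fix one instance of (c) or (d). There are at least $m-3$ candidates in $Y_2\sm Z$ or in $Y\sm Z$, respectively. They succeed independently, each with probability at least some $\varepsilon>0$ which does not depend on $m$. There are $O(m^3)$ instances, and $m^3(1-\varepsilon)^{m-3}\to0$. So for large $m$, some choice satisfies (a), (c) and (d).

Now we realize the orbits by primes, one after the other, starting with those in $Q_1$. Let $\Sigma$ be the union of $S_1$ and the orbits already realized. The dual of $V(\Sigma)$ is the direct sum of the dual of $V_1$ and the lines $\F_p\chi_\fb$, $\fb\in\Sigma\sm S_1$. Hence Lemma~\ref{cheb} provides a prime $\q$ and a character $\chi_\q$ for the next representative, with the required values of $\theta(\q)$, of $\lambda(\q,\fb)$ for $\fb\in\Sigma\sm S_1$, and of $\lambda(\fa,\q)$ for $\fa\in E_1\cup(\Sigma\sm S_1)$. We put $\chi_{\gamma\q}=\gamma\chi_\q$. The values for the conjugates of $\q$ are then correct by equivariance. For the orbits in $Q_2$, we use Lemma~\ref{level} below in place of Lemma~\ref{cheb} and take the level larger than all previous ones. This gives (b).
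\end{proof}

\begin{lemma}\label{level}
Let $\Sigma$ be as in the last proof. The level of $\q$ in Lemma~\ref{cheb} can be made arbitrarily large whenever $v$ maps to zero in $V_1$.
\end{lemma}

\begin{proof}
Let $M$ be the extension of $k$ with group $V(\Sigma)$. The primes in $\Sigma\sm S_1$ do not divide $p$, so $M\cap k(\mu_{p^n})$ is unramified outside $S_1$. Hence $v$ extends to an automorphism of $M(\mu_{p^n})$ which fixes $\mu_{p^n}$. As $M(\mu_{p^n})$ is abelian over $k$, the proof of Lemma~\ref{cheb} applies.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{local}}

Put $S'=S_1\cup Q$, $T_1=S'\sm S$ and $G=G_{S'}(p)$. Then $E=E_1\cup Q$ contains $T_1$. For $\fa\in E$, the group $\Gal(k_\fa(p)|k_\fa)$ is generated by a generator $\tau_\fa$ of inertia and a Frobenius lift $\sigma_\fa$, with the single relation
\begin{equation}\label{tame}
\sigma_\fa\tau_\fa\sigma_\fa^{-1}=\tau_\fa^{N(\fa)}.
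\end{equation}
Let $\xi_\fa$ and $\eta_\fa$ be the images of $\tau_\fa$ and $\sigma_\fa$ in $V=V(S')$. For $\fb\in Q$ we normalize $\chi_\fb(\xi_\fb)=1$ and $\chi_\fb(\eta_\fb)=0$. Identifying $V_1$ with the common kernel of the $\chi_\fb$ in $V$, we have
\[
V=V_1\oplus\bigoplus_{\fb\in Q}\F_p\xi_\fb,\qquad\eta_\fa=\theta(\fa)+\sum_{\fb\in Q,\ \fb\neq\fa}\lambda(\fa,\fb)\,\xi_\fb\quad\text{for }\fa\in Q .
\]
The $\xi_\p$ with $\p\in E_1$ lie in $V_1$. By (\ref{cft}) for $\Sigma=\varnothing$, the linear relations among them come from $K(\varnothing)$. So (\ref{three}) shows that the $\xi_\fa$, $\fa\in E$, are pairwise linearly independent.

We decompose $V=U\oplus W$ with
\[
U=\bigoplus_{\fb\in Y}\F_p\xi_\fb,\qquad W=V_1\oplus\bigoplus_{\fc\in Q\sm Y}\F_p\xi_\fc ,
\]
and put
\[
(u_\fa,w_\fa)=\begin{cases}(\xi_\fa,\ \eta_\fa)&\text{for }\fa\in Y,\\[2pt]
\big(\sum_{\fb\in Y}\lambda(\fa,\fb)\,\xi_\fb,\ \xi_\fa\big)&\text{for }\fa\in E\sm Y.\end{cases}
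\]
In the first case $\eta_\fa\in W$ by (a). In the second case $u_\fa$ is the $U$-component of $\eta_\fa$. Here and below, (a)--(d) refer to Proposition~\ref{choice}. By (c) and (d), all $u_\fa$ and $w_\fa$ are nonzero.

\begin{lemma}\label{check}
The family $(u_\fa,w_\fa)_{\fa\in E}$ satisfies {\rm (C1)}, {\rm (C2)} and {\rm (C3)}.
\end{lemma}

\begin{proof}
(C1) Let $t=\sum\kappa_\fa\,u_\fa\otimes w_\fa$ have rank at most one. We have to show that at most one $\kappa_\fa$ is nonzero. Write $t=\sum_{\fb\in Y}\xi_\fb\otimes t_\fb$. The `rows'
\[
t_\fb=\kappa_\fb\eta_\fb+\sum_{\fa\in E\sm Y}\kappa_\fa\lambda(\fa,\fb)\,\xi_\fa
\]
lie on one line in $W$. For $\fc\in Q_2$, the $\xi_\fc$-coordinate of $t_\fb$ is $\kappa_\fb\lambda(\fb,\fc)+\kappa_\fc\lambda(\fc,\fb)$.

Suppose that $\kappa_{\fb_0}\neq0$ for some $\fb_0\in Y$. Given $\fb\in Y\sm\{\fb_0\}$, use (c) to find $\fc$ with $\lambda(\fb_0,\fc)=1$ and $\lambda(\fc,\fb_0)=\lambda(\fb,\fc)=\lambda(\fc,\fb)=0$. The $\xi_\fc$-coordinate of $t_{\fb_0}$ is nonzero and that of $t_\fb$ is zero. So $t_{\fb_0}$ is the only nonzero row. In particular, there is at most one such $\fb_0$.

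Now let $\fa\neq\fa'$ be in $E\sm Y$. By (d) there is a $\fb\in Y$, different from $\fb_0$ if the latter exists, with $\lambda(\fa,\fb)=1$, $\lambda(\fa',\fb)=0$ and $\lambda(\p,\fb)=0$ for all $\p\in E_1\sm\{\fa\}$. Modulo the $\xi_\fc$ with $\fc\in Q\sm\{\fa,\fa'\}$, the row $t_\fb$ equals $\kappa_\fa\xi_\fa$. If $\fb_0$ exists, this gives $\kappa_\fa=0$. In any case, another row is congruent to $\kappa_{\fa'}\xi_{\fa'}$ by symmetry, so $\kappa_\fa\kappa_{\fa'}=0$. This proves (C1).

(C2) The family $(u_\fa)$ contains the basis $(\xi_\fb)_{\fb\in Y}$, and it is rich by (c). By (d), there are $\fb_1,\dots,\fb_s\in Y$ such that the $\theta(\fb_i)$ form a basis of $V_1$. The $\eta_{\fb_i}$ and the $\xi_\fc$ with $\fc\in Q\sm Y$ form a basis of $W$, which is contained in the family $(w_\fa)$. If $\fb\in Y$ and $\theta(\fb)=\sum t_i\theta(\fb_i)$, then the coordinates of $\eta_\fb$ are the $t_i$ and the numbers $\lambda(\fb,\fc)-\sum t_i\lambda(\fb_i,\fc)$. By (d), any three of them can be prescribed.

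(C3) The assertion on $U$ is clear, and $w_\fa\in W_0$ for all $\fa\notin Y$. For $\fb\in Y$, (d) gives another $\fb'\in Y$ with $\theta(\fb')=\theta(\fb)$. Then $w_\fb\equiv w_{\fb'}\bmod W_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{local}]
By (\ref{three}), no nontrivial element of $K(\varnothing)$ is a local $p$-th power at all primes in $S'$. Since $\zeta_p\notin k$, Corollary 4.3 and Theorem 3.6 of \cite{marked} show that
\[
H^2_{et}(X\sm S',\F_p)\stackrel{\sim}{\longrightarrow}\bigoplus_{\p\in S'}H^2(k_\p,\F_p)
\]
and that $H^i_{et}(X\sm S',\F_p)=0$ for $i\geq3$. By our assumption on $S\cap S_p$, the summand at $\p$ has dimension $1$ for $\p\in E$ and vanishes otherwise.

Choose a minimal presentation $F\to G$ whose generators map to a basis of $U$ and a basis of $W$, and lift the images of the $\sigma_\fa$ and $\tau_\fa$ to $F$. As $\phi_2$ is injective, $H^2(G,\F_p)$ injects into the sum of the local groups. Dually, the relations (\ref{tame}) define $G$. The Frattini subgroup of $F$ has weight at least $4$, so $\{\ini\sigma_\fa,\ini\tau_\fa\}=\{u_\fa,w_\fa\}$. By Lemma~\ref{check}, $G$ has a presentation of the form (\ref{pres}), and all results of Section~3 apply.

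In particular, $\cd G=2$. The $\#E$ relations are independent, so $\phi_2$ is bijective. This proves Theorem~\ref{main}\,(i). The group $D_\fa$ is a decomposition group of $\fa$, and we saw in Section~3 that $\Gal(k_\fa(p)|k_\fa)\to D_\fa$ is bijective. Together with Proposition~\ref{tori}, this proves Theorem~\ref{local}. Theorem~\ref{main}\,(iii) is Proposition~\ref{finite}.

\smallskip
It remains to prove Theorem~\ref{main}\,(ii). Let $\alpha\in\Aut(G)$, and let $\pi$ be the induced permutation of $E$. On $V$ we have
\[
\alpha\xi_\fa=s_\fa\,\xi_{\pi\fa},\qquad s_\fa\in\F_p^\times .
\]
The isomorphism $D_\fa\to D_{\pi\fa}$ respects the characters by which these groups act on their inertia subgroups. The character of $D_\fa$ is injective modulo inertia and maps $\sigma_\fa$ to $N(\fa)$. Hence $\pi$ preserves levels, and
\begin{equation}\label{frob}
\alpha\eta_\fa\equiv\eta_{\pi\fa}\bmod\F_p\xi_{\pi\fa}\qquad\text{if }N(\pi\fa)=N(\fa).
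\end{equation}
By (b), for every $\fc\in Q_2$ there is a unique $\gamma_\fc\in\Delta$ with $\pi\fc=\gamma_\fc\fc$. We apply $\chi_\fb$ to (\ref{frob}) for $\fa=\fc$ and use $\theta(\fc)=0$. For all $\fc\in Q_2$ and $\fb\in Q\sm\Delta\fc$ this gives
\begin{equation}\label{sym}
\lambda(\fc,\gamma_\fc^{-1}\fb)=\begin{cases}s_{\pi^{-1}\fb}\,\lambda(\fc,\pi^{-1}\fb)&\text{if }\pi^{-1}\fb\in Q,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $\fc_1,\fc_2\in Q_2$ lie in different orbits. By (c), there is a $\fc\in Q_2$ outside these orbits such that $\lambda(\fc,-)$ is the characteristic function of $\{\fc_1,\fc_2\}$ on $\Delta\fc_1\cup\Delta\fc_2$. Then (\ref{sym}) for $\fb=\pi\fc_i$ shows $\gamma_\fc^{-1}\pi\fc_i=\fc_i$, so $\gamma_{\fc_1}=\gamma_\fc=\gamma_{\fc_2}$. Therefore all $\gamma_\fc$ are equal. After composing $\alpha$ with the conjugation by a suitable element of $\Gal(k_{S'}(p)|k^\Delta)$, we may assume that $\gamma_\fc=1$ for all $\fc\in Q_2$.

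Next let $\fb\in Q$. By (c), there is a $\fc\in Q_2\sm\Delta\fb$ with $\lambda(\fc,\fb)=1$, and with $\lambda(\fc,\pi^{-1}\fb)=0$ in case $\pi^{-1}\fb\in Q\sm\{\fb\}$. Now (\ref{sym}) forces $\pi\fb=\fb$ and $s_\fb=1$. So $\alpha$ fixes all $\xi_\fb$ with $\fb\in Q$, and (\ref{frob}) becomes
\[
\alpha\theta(\fb)-\theta(\fb)\in\F_p\xi_\fb .
\]
By (d), every element of $V_1$ equals $\theta(\fb)$ for two different primes $\fb$. Hence $\alpha$ fixes $V_1$ as well. Thus $\alpha$ is trivial on $V$, and it is inner by Proposition~\ref{inner}.

This shows that $\Delta\to\Out(G)$ is surjective. An element of $\Aut(X\sm S')$ which acts trivially on $V$ fixes the primes in $Q$, so it is the identity. Therefore $\Aut(X\sm S')\to\Out(G)$ is injective, and we obtain $\Delta=\Aut(X\sm S')\cong\Out(G)$. Finally, Proposition~\ref{tori}\,(i) shows that a central element of $G$ lies in every $D_\fa$, and hence is trivial. So $\Gal(k_{S'}(p)|k^\Delta)\to\Aut(G)$ is an isomorphism.
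\end{proof}

\noindent
{\bf Remark:} Every finite group is a subgroup of $\Aut(k)$ for some totally real number field $k$. For each odd $p$, it is therefore isomorphic to $\Out(G_S(p))$ for a tame arithmetic curve which is a $K(\pi,1)$ for $p$. This parallels Kojima's theorem \cite{Ko} on isometry groups of hyperbolic $3$-manifolds.

\end{document}
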